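\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{pro}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{exa}[equation]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Freedom matroids require large fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper concerns the finite fields over which freedom matroids can be represented. The description of these matroids by words relates them to triangular matrices, and we show that a field admitting an $n\times n$ totally nonsingular triangular matrix has at least $2^{2^{c\sqrt{\log n}}}$ elements. Hence the matrices over fields of polynomial size to which Pudl\'ak reduced the construction of tree codes do not exist.
\end{abstract}

\maketitle

\section{Introduction}

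Many optimal constructions in coding theory and cryptography amount to representing a prescribed matroid over a finite field, and their cost is governed by the size of that field. For uniform matroids, which correspond to maximum distance separable codes and to threshold secret sharing, a field of linear size suffices. The simplest generalization of a uniform matroid is obtained by prescribing a chain of flats and imposing no other dependencies. These matroids were introduced by Crapo \cite{cr}, and are known as freedom, nested, or Schubert matroids. Among them is the Catalan matroid \cite{ar}, whose representations are the {\it totally nonsingular triangular matrices}: triangular matrices in which a minor vanishes only when the triangular shape forces it to.

Such matrices have been sought in several contexts. Pudl\'ak \cite{pu} reduced the construction of asymptotically good tree codes, a problem going back to Schulman \cite{sc}, to the construction of $n\times n$ totally nonsingular triangular matrices over fields with polynomially many elements, and left open whether these exist. Fields of order $2^{O(n)}$ are known to suffice, and the Pascal matrix, which is an example over the rationals, underlies the tree codes of Cohen, Haeupler and Schulman \cite{chs}. Toeplitz examples are the superregular matrices of convolutional coding (\cite{grs}, \cite{hst}), and representations of freedom matroids are the ideal linear schemes for hierarchical threshold secret sharing (\cite{ta}, \cite{bpwx}). The closest lower bounds that we know are those of Gopi, Guruswami and Yekhanin \cite{ggy}, for maximally recoverable codes, whose matroids are not freedom matroids, and of Chen \cite{ch}, who showed that a convolutional code of block length $n$ with a maximum distance profile of length $L$ needs a field of order $\Omega_L(n^{L-1})$. The latter result concerns block Toeplitz matrices with a fixed number of blocks.

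Here we answer Pudl\'ak's question in the negative. We prove that if an $n\times n$ totally nonsingular triangular matrix exists over a field of order $q$, and $n\geq 3$, then
$$
q\;\geq\; 2^{2^{c\sqrt{\log n}}},
$$
where $c>0$ is an absolute constant. This bound exceeds every quasipolynomial function of $n$, holds in every characteristic, and assumes no Toeplitz or other structure. A gap remains between it and the upper bound $2^{O(n)}$.

We use the description of freedom matroids by words with which Crapo and Schmitt \cite{cs} showed that a point and a loop generate a free subalgebra of the algebra of matroids. In a freedom matroid $M_w$, what is nonzero is decided by comparison with the word $w$. In their proof, successive restrictions and contractions therefore give a triangular system, which can be controlled one diagonal term at a time. A triangular structure also appears in representations. Comparison with $w$ tells us which minors are nonzero, and triangularity makes the effect of a later contraction independent of the choice of an earlier one. This lets us bound the entropy of a random contraction term by term, and increase it until the field is too small to hold it. We also borrow from additive combinatorics. The way we generate large sets in a field comes from \cite{bkt} and \cite{gk}, the use of submodularity of entropy for linear forms follows \cite{ru} and \cite{tao}, and the scheme of repeatedly trading several random field elements for one of higher entropy is modeled on the condensers of \cite{bkssw}. All that we need from these sources is proved below.

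\section{Freedom matroids and triangular matrices}

Throughout, $F$ is a finite field of order $q$, logarithms are to base $2$, and $[n]=\{1,\dots,n\}$. For sets of integers $I=\{i_1<\cdots<i_r\}$ and $J=\{j_1<\cdots<j_r\}$, we write $I\leq J$ if $i_k\leq j_k$ for all $k$. This holds if and only if there is a bijection $f\colon I\to J$ with $i\leq f(i)$ for all $i\in I$, and also if and only if every initial segment of the integers contains at least as many elements of $I$ as of $J$.

Let $w$ be a word of length $N$ on $\{0,1\}$, and let $T\subseteq[N]$ be the set of positions of its ones. The {\it freedom matroid} $M_w$ is the matroid on $[N]$ whose bases are the $|T|$-element sets $B$ with $B\geq T$ (see \cite[Section 6]{cs}).

Let $A$ be a matrix with rows $a_1,\dots,a_n$ and at least $n$ columns. We write $v(j)$ for the $j$th entry of a row vector $v$, and $A[I,J]$ for the submatrix with rows $I$ and columns $J$. We call $A$ {\it totally nonsingular triangular} if $a_i(j)=0$ whenever $j<i$, and $\det A[I,J]\neq0$ whenever $I\leq J$. All other minors of such a matrix are zero, since each term in their expansions is zero.

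\begin{pro}\label{pro:matrix}
If the factor $10$ occurs $k$ times in $w$, and $M_w$ is representable over $F$, then there is a $k\times k$ totally nonsingular triangular matrix over $F$. Conversely, if there is such a matrix, then the Catalan matroid $M_{(10)^k}$ is representable over $F$.
\end{pro}

\begin{proof}
Choose a representation in which the columns indexed by $T$ form an identity matrix, and let $A'$ consist of the remaining columns, with rows indexed by $T$. The minor $\det A'[I,J]$ is nonzero if and only if $(T\setminus I)\cup J\geq T$, that is, if and only if every initial segment of $[N]$ contains at least as many elements of $I$ as of $J$. Keep only the rows and columns that correspond to the letters of the $k$ factors $10$, and give the label $i$ to the row and the column coming from the $i$th factor. The condition then becomes $I\leq J$. For $w=(10)^k$ nothing has been discarded, and the argument may be reversed.
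\end{proof}

\begin{exa}\label{exa:three}
The matrix with rows $(1,1,2)$, $(0,1,1)$ and $(0,0,1)$ is totally nonsingular triangular over the field of order $3$. There is no $3\times3$ example over the field of order $2$, because all entries on and above the diagonal would equal $1$, and $A[\{1,2\},\{2,3\}]$ would be singular.
\end{exa}

\section{Patterns and slopes}

A {\it staircase} of size $n$ is an $n\times(n+2)$ totally nonsingular triangular matrix. Fix a staircase $A$. A {\it pattern} is a pair $\pi=(I,J)$, consisting of a set of rows and a set of columns, with $I\leq J$. We allow the empty pattern, and write $(i,y)$ for $(\{i\},\{y\})$. A pattern {\it lies in} an interval $R$ if $I\cup J\subseteq R$. Two patterns are {\it disjoint} if they share no row and no column, in which case their union is again a pattern.

For a row vector $v$ and a pattern $\pi=(I,J)$, we denote by $v^\pi$ the unique vector that vanishes on $J$ and differs from $v$ by a linear combination of the rows $a_i$, $i\in I$. This is the linear operation that corresponds to contracting the elements of $J$. We write $v_Y$ for the restriction of $v$ to a set $Y$ of columns.

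\begin{lem}\label{lem:reduce}
Let $\pi=(I,J)$ be a pattern.
\begin{enumerate}
\item[(a)] The map $v\mapsto v^\pi$ is linear, and $v^\pi-v$ depends only on $v_J$. If $y<i$ for all $i\in I$, then $v^\pi(y)=v(y)$.
\item[(b)] If $\sigma$ is a pattern disjoint from $\pi$, and every column of $\sigma$ precedes every row of $\pi$, then $v^{\sigma\cup\pi}=(v^\sigma)^\pi$.
\item[(c)] If $(i,y)$ is a pattern disjoint from $\pi$, then $a_i^\pi(y)\neq0$, and
$$
v^{\pi\cup(i,y)}\;=\;v^\pi-\frac{v^\pi(y)}{a_i^\pi(y)}\,a_i^\pi .
$$
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from the definition and the triangular shape of $A$. By (a), the vector $(v^\sigma)^\pi$ still vanishes on the columns of $\sigma$, and this gives (b). For (c), note that $\det A[I\cup i,J\cup y]=\pm\, a_i^\pi(y)\det A[I,J]$ is nonzero, and that the right-hand side of the formula has the properties which define the left-hand side.
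\end{proof}

A {\it state} of $A$ is a vector $e=a_i^\sigma$, where $\sigma$ is a pattern lying in $[n]$ and $i$ is not a row of $\sigma$. By Lemma \ref{lem:reduce}(c), its last two entries are nonzero, and we call $e(n+2)/e(n+1)$ its {\it slope}. We denote by $\Lambda(A)$ the set of slopes of all states, and by $K(A)$ the subfield of $F$ generated by all quotients of two slopes. The rows of $A$ are states with distinct slopes, and so
\begin{equation}\label{eq:trivial}
n\;\leq\;|\Lambda(A)|\;\leq\;q-1.
\end{equation}

\begin{exa}
Over the field of order $5$, the staircase with rows $(1,1,1,1)$ and $(0,2,1,3)$ has three slopes: $1$ and $3$, from its rows, and $4$, from the state $a_2^{(1,2)}=a_2-2a_1=(3,0,4,1)$.
\end{exa}

\begin{lem}\label{lem:sub}
Let $R\subseteq[n]$ be an interval of $\ell$ integers, let $\pi$ be a pattern whose rows all follow $R$, and let $y,y'$ be distinct columns that follow $R$ and are not columns of $\pi$. Then the vectors $a_i^\pi$, for $i\in R$, restricted to the columns $R$, $y$, $y'$ in this order, form a staircase $A(R,\pi,y,y')$ of size $\ell$. Its slopes are the quotients $e(y')/e(y)$, where $e=a_i^{\sigma\cup\pi}$, the pattern $\sigma$ lies in $R$, and $i\in R$ is not a row of $\sigma$.
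\end{lem}

\begin{proof}
By Lemma \ref{lem:reduce}(a), the new matrix agrees with $A$ in the columns $R$, and is thus triangular. Each of its patterns is a pattern of $A$ disjoint from $\pi$. The corresponding minor is, up to sign, the minor of $A$ given by the union of the two patterns, divided by the minor given by $\pi$, and hence is nonzero. Reducing $a_i^\pi$ by $\sigma$, using the new rows, produces a vector with the properties which define $a_i^{\sigma\cup\pi}$.
\end{proof}

In particular, for $\ell\leq n$, the last $\ell$ rows and last $\ell+2$ columns of $A$ form a staircase whose slopes all belong to $\Lambda(A)$. Hence a lower bound on $|\Lambda|$ or $|K|$ that holds for all staircases of size $\ell$ over $F$ holds also for all larger ones.

\begin{lem}\label{lem:rigid}
If $A$ is a staircase of size $n$, then there is a staircase of size $n$ over $K(A)$.
\end{lem}

\begin{proof}
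Scale the rows so that $a_i(n+1)=1$ for all $i$, and the last column so that $a_1(n+2)=1$. This multiplies all slopes by one constant, and makes $1$ a slope, so all slopes now belong to $K(A)$. In particular $\lambda_i=a_i(n+2)$ belongs to $K(A)$. Suppose that $1<i\leq j\leq n$, and let $u=a_i(j)/a_1(j)$. The state $a_i^{(1,j)}=a_i-ua_1$ has slope $\lambda=(\lambda_i-u)/(1-u)$. Since $\lambda_i\neq1$, we have $\lambda\neq1$, and $u=(\lambda-\lambda_i)/(\lambda-1)$ belongs to $K(A)$. Dividing column $j$ by $a_1(j)$, for each $j\leq n$, therefore puts all entries in $K(A)$.
\end{proof}

\section{Entropy of linear forms}

We write $H(X\mid Z)$ for conditional Shannon entropy; all random variables take finitely many values. Besides the chain rule, and the fact that further conditioning does not increase entropy, we use submodularity in the following form: if $V$ is a function of $X$, and is also a function of $Y$, then
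\begin{equation}\label{eq:submod}
H(V\mid Z)+H(X,Y\mid Z)\;\leq\;H(X\mid Z)+H(Y\mid Z).
\end{equation}
We begin with two facts about finite fields. The first is a form of the basic argument of \cite{bkt} and \cite{gk}, and the second is the second moment estimate used in \cite{ggy}.

\begin{lem}\label{lem:generate}
Suppose that $B\subseteq F\setminus\{0\}$ contains $1$, has at least two elements, and generates the subfield $K$. Then there is a set $\Gamma\subseteq K$, with $|\Gamma|\geq\min(|B|^{16},|K|)$, each element of which is the value of an expression in the four arithmetic operations having at most $7^4$ arguments, all taken from $B$.
\end{lem}

\begin{proof}
Given $X\subseteq K$ with $|X|\geq2$, let $R$ be the set of quotients $(x_1-x_2)/(x_3-x_4)$, where $x_i\in X$ and $x_3\neq x_4$. If some $\xi$ in $(R+1)\cup BR$ lies outside $R$, put $X'=X+\xi X$. The map $(x,x')\mapsto x+\xi x'$ is then injective, and so $|X'|=|X|^2$. Otherwise, since $R$ is finite, we have $R+1=R$ and $bR=R$ for all $b\in B$. For any product $p$ of elements of $B$, it follows that $R+p=p(R+1)=R$. Every element of $K$ is a sum of such products, and $0\in R$, so $R=K$; in this case put $X'=R$.

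In either case $|X'|\geq\min(|X|^2,|K|)$, and each element of $X'$ is given by an expression with at most seven arguments from $X\cup B$. Apply this construction four times, starting from $X=B$.
\end{proof}

\begin{lem}\label{lem:planes}
Any $M$ affine planes in $F^3$, no two of which are parallel, leave at most $q^4/M$ points uncovered.
\end{lem}

\begin{proof}
For a uniformly random point, the $M$ events that it lies on the given planes are pairwise independent, and each has probability $1/q$. The number that occur has mean $M/q$ and variance at most $M/q$. By Chebyshev's inequality, it is zero with probability at most $q/M$.
\end{proof}

\begin{pro}\label{pro:gain}
There is an absolute constant $\gamma>0$ with the following property. Let $\Lambda_2$ and $\Lambda_3$ be nonempty subsets of $F\setminus\{0\}$, with $|\Lambda_2|\geq2$. Let $K$ be the subfield generated by the quotients of elements of $\Lambda_2$, and let $G=\min(|\Lambda_2|^{16},|K|)$. Suppose that $W=(W_1,W_2,W_3)$ is a random vector in $F^3$ which, given any value of the random variable $Z$, takes at most $G^{2.9}$ values, and that $\delta=\frac13H(W\mid Z)\geq120$. Then one of the variables
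\begin{equation}\label{eq:list}
W_1,\quad W_2,\quad W_3,\quad W_t-\lambda W_1\qquad(t\in\{2,3\},\ \lambda\in\Lambda_t)
\end{equation}
has entropy at least $(1+\gamma)\delta$, given $Z$.
\end{pro}

\begin{proof}
After scaling $W_t$ and $\Lambda_t$ by a common constant, for $t=2,3$, we may assume that $1$ belongs to both $\Lambda_2$ and $\Lambda_3$. Regard the nonzero linear forms in $X_1,X_2,X_3$, up to scalars, as the points of a projective plane, and define the {\it excess} of a point $\varphi$ to be $H(\varphi(W)\mid Z)-\delta$. Let $\kappa$ be the greatest excess of the forms in \eqref{eq:list}. Then $\kappa\geq0$, because $3\delta\leq\sum_iH(W_i\mid Z)$.

Suppose that $\varphi$ is the intersection of two distinct lines $\varphi_1\varphi_2$ and $\varphi_3\varphi_4$. The four values $\varphi_i(W)$ determine $W$, and so \eqref{eq:submod} gives
$$
H(\varphi(W)\mid Z)+3\delta\;\leq\;\sum_{i=1}^4H(\varphi_i(W)\mid Z).
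$$
Thus the excess of $\varphi$ is at most the sum of the excesses of the $\varphi_i$. Any point constructed from the forms in \eqref{eq:list} by $s$ such steps therefore has excess at most $4^s\kappa$.

We now use von Staudt's constructions. Let
\begin{gather*}
P_\alpha=X_2-\alpha X_1,\qquad P'_\alpha=X_3-\alpha X_1,\qquad P''_\alpha=X_3-\alpha X_2,\\
E_{\alpha,\beta}=X_3-\alpha X_1-\beta X_2 .
\end{gather*}
The point $E_{\alpha,\beta}$ is the intersection of the lines $P'_\alpha X_2$ and $P''_\beta X_1$. Each of the following identities exhibits its left-hand side as the intersection of a coordinate line $X_iX_j$ with the line through the two points on the right:
\begin{alignat*}{2}
P''_1&=P'_1-P_1,&\qquad P'_\alpha&=P_\alpha+P''_1,\\
P_\alpha&=P'_\alpha-P''_1,& P''_\alpha&=P'_\alpha-\alpha P_1,\\
P'_{\alpha\beta}&=P''_\alpha+\alpha P_\beta,& \beta P_{\alpha/\beta}&=P'_\alpha-P''_\beta\quad(\beta\neq0),\\
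P'_{\alpha+\beta}&=E_{\alpha,1}+P_\beta,& P_{\alpha-\beta}&=P'_\alpha-E_{\beta,1}.
\end{alignat*}
Hence from $P_\alpha$ and $P_\beta$ we can construct $E_{\alpha,\beta}$, $P_{\alpha\pm\beta}$, $P_{\alpha\beta}$ and $P_{\alpha/\beta}$ in a bounded number of steps. Let $\Gamma$ be the set given by Lemma \ref{lem:generate} for $B=\Lambda_2$. It follows that, for all $\alpha,\beta\in\Gamma$, the point $E_{\alpha,\beta}$ has excess at most $C\kappa$, where $C$ is an absolute constant.

Choose $\alpha$ and $\beta$ independently and uniformly from $\Gamma$. The form $E_{\alpha,\beta}$ takes the same value at two given distinct vectors with probability at most $1/G$. Fix a value $z$ of $Z$, let $p$ be the conditional distribution of $W$, and write $\iota(x)=-\log p(x)$ for $x$ in its support. By Jensen's inequality, the average of $H(E_{\alpha,\beta}(W)\mid Z=z)$ is at least
$$
-\sum_xp(x)\log\Bigl(p(x)+\frac1G\Bigr)\;\geq\;\sum_xp(x)\min(\iota(x),\log G)-1 .
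$$
Put $\theta=2.9$. Then $\theta\min(\iota,\log G)\geq\iota-\max(0,\iota-\theta\log G)$. Since $r\log(1/r)\leq1$ for all $r>0$, each of the at most $G^\theta$ terms $p(x)\max(0,\iota(x)-\theta\log G)$ is at most $G^{-\theta}$. The average is therefore at least $H(W\mid Z=z)/\theta-2$. Averaging also over $z$, we find that some $E_{\alpha,\beta}$ has excess at least
$$
\frac{3\delta}{2.9}-2-\delta\;=\;\frac{\delta}{29}-2\;\geq\;\frac{\delta}{58}.
$$
Hence $\kappa\geq\delta/(58C)$, and we may take $\gamma=1/(58C)$.
\end{proof}

\section{Growth of slope sets}

The next proposition says that a modest increase in the size of a staircase squares its number of slopes, until the field is exhausted. In the proof, the beginning of the staircase supplies a random state, and the rest is used to concentrate the entropy of that state in a single entry.

\begin{pro}\label{pro:growth}
There is an absolute constant $b$, a positive integer, with the following property. Let $Q\geq2$ and $\ell\geq1$ be integers such that every staircase $B$ of size $\ell$ over $F$ has at least $Q$ slopes and satisfies either $K(B)=F$ or $|K(B)|\geq Q^{10}$. If $A$ is a staircase over $F$ of size $n\geq\ell\,(2\log Q)^b$, then
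$$
Q<q^{4/7}\qquad\text{and}\qquad|\Lambda(A)|\geq\min(Q^2,q^{4/7}).
$$
\end{pro}

\begin{proof}
Write $\Lambda=\Lambda(A)$, and suppose that the conclusion fails, so that one of the following holds:
$$
\text{(I)}\quad|\Lambda|<\min(Q^2,q^{4/7}),\qquad\qquad\text{(II)}\quad Q\geq q^{4/7}.
$$
In either case $|\Lambda|\leq Q^2$.

Let $d\geq0$ be the least integer such that $120(1+\gamma)^d>6\log Q$, and put
$$
m=2^{240},\qquad U=3^d(\ell+1),\qquad k=U\lceil\log Q\rceil,\qquad h=(m+1)k+2 .
$$
Define $n_0=k$ and $u_0=1$, and let $n_j=2\ell+3n_{j-1}$ and $u_j=2\ell+3u_{j-1}$ for $j\geq1$. Then $u_d\leq U$ and $n_d\leq3^d(k+\ell)$. Since $3^d$ is bounded by a fixed power of $2\log Q$, we may choose the constant $b$ so that $n\geq h+n_d$. By \eqref{eq:trivial} we then have $q>m$.

\medskip
\noindent{\it The random state.}
Let $D$ be a uniformly random $k$-element subset of the $mk$ columns $k+2,\dots,h-1$, and let $\sigma_D$ be the pattern $(\{2,\dots,k+1\},D)$. Let $v$ be the multiple of $a_1^{\sigma_D}$ with $v(h)=1$. Among these $mk$ columns, $v$ vanishes precisely on $D$, and so
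$$
H(v)\;=\;\log\binom{mk}{k}\;\geq\;240k .
$$
We need three further properties of $v$.

\begin{enumerate}
\item[(i)] The vector $v$ is determined by its entries in any $k$ columns that follow $h$.
\item[(ii)] If all rows of a pattern $\pi$ are at least $h$, and $y\geq h$ is not a column of $\pi$, then $v^\pi(y)\neq0$.
\item[(iii)] If $\pi$ lies in $(h,n]$, and $y_1,\dots,y_t\in(h,n]$ are not columns of $\pi$, then $(v^\pi(y_1),\dots,v^\pi(y_t))$ takes at most $|\Lambda|^{t+2}$ values.
\end{enumerate}

Property (i) holds because $v$ is a combination of the first $k+1$ rows, and these rows form a nonsingular matrix with the column $h$ and any $k$ later columns. For $\pi$ as in (ii), Lemma \ref{lem:reduce}(b) shows that $v^\pi$ is a nonzero multiple of $a_1^{\sigma_D\cup\pi}$. This proves (ii), and shows that the slope of $v^\pi$ belongs to $\Lambda$ whenever $\pi$ lies in $[h,n]$.

To prove (iii), put $u=v^\pi$ and $g=a_h^\pi$, noting that $g$ is not random and that $u(h)=1$. The vectors $(u(n+1),u(n+2))$ and $(g(n+1),g(n+2))$ are linearly independent, because $v^{\pi\cup(h,n+1)}(n+2)\neq0$. For each $y\in\{h,y_1,\dots,y_t\}$, it follows that the slope of $u$ and the slope of
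$$
v^{\pi\cup(h,y)}\;=\;u-\frac{u(y)}{g(y)}\,g
$$
together determine $u(y)/u(n+1)$. Thus $t+2$ elements of $\Lambda$ determine all the quotients $u(y_i)/u(h)=u(y_i)$.

\medskip
\noindent{\it The inductive claim.}
We prove the following, by induction on $j$, for $0\leq j\leq d$.

\begin{quote}
Let $R\subseteq(h,n]$ be an interval of $n_j$ integers, and let $Y\subseteq(h,n]$ satisfy $|Y|+u_j\leq U$. Then there are a set $Y'\subseteq R$ with $|Y'|\leq u_j$, a pattern $\pi$ lying in $R$ whose columns belong to $Y'$, and an element $y\in Y'$ that is not a column of $\pi$, such that
$$
H(v^\pi(y)\mid v_Y)\;\geq\;120(1+\gamma)^j .
$$
\end{quote}

This will complete the proof. Indeed, for $j=d$ and $Y=\emptyset$ it gives $H(v^\pi(y))>6\log Q\geq3\log|\Lambda|$, contrary to (iii).

Suppose that $j=0$. By (iii), applied to the empty pattern, we have $H(v_Y)\leq3|Y|\log|\Lambda|\leq6U\log Q\leq120k$. Hence $H(v\mid v_Y)\geq120k$. By (i), one of the $k$ columns $y$ of $R$ satisfies $H(v(y)\mid v_Y)\geq120$. We take $Y'=\{y\}$ and the empty pattern.

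Now suppose that $j\geq1$. Divide $R$ into consecutive intervals $S_1$, $S_2$, $R_1$, $R_2$, $R_3$, the first two having $\ell$ elements each and the others $n_{j-1}$ each. Put $Y_1=Y\cup S_1\cup S_2$. For $i=1,2,3$ in turn, apply the induction hypothesis to $R_i$ and $Y_i$, obtaining $Y'_i$, $\pi_i$ and $y_i$, and put $Y_{i+1}=Y_i\cup Y'_i$. This is permitted because $|Y_i|+u_{j-1}\leq|Y|+u_j$. Define
$$
\pi=\pi_1\cup\pi_2\cup\pi_3,\qquad W_i=v^\pi(y_i),\qquad Z=v_{Y_1},
$$
and let $Y'=S_1\cup S_2\cup Y'_1\cup Y'_2\cup Y'_3$, so that $|Y'|\leq u_j$.

By parts (a) and (b) of Lemma \ref{lem:reduce}, the vector $W=(W_1,W_2,W_3)$ has a triangular form: $W_i$ is a function of $v_{Y_{i+1}}$, and $W_i-v^{\pi_i}(y_i)$ is a function of $v_{Y_i}$. Therefore
\begin{equation}\label{eq:chain}
H(W\mid Z)\;\geq\;\sum_{i=1}^3H(W_i\mid v_{Y_i})\;=\;\sum_{i=1}^3H(v^{\pi_i}(y_i)\mid v_{Y_i})\;\geq\;360(1+\gamma)^{j-1}.
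\end{equation}
The same two parts of the lemma show that, for every pattern $\sigma$ lying in $S_1\cup S_2$,
\begin{equation}\label{eq:shift}
v^{\sigma\cup\pi}(y_i)\;\equiv\;W_i\qquad(i=1,2,3),
\end{equation}
where $\equiv$ means that the difference of the two sides is a function of $Z$.

For $t=2,3$, let $\Lambda_t$ be the set of slopes of the staircase $A(S_2,\pi,y_1,y_t)$ of Lemma \ref{lem:sub}. Each $\lambda\in\Lambda_t$ has the form $e(y_t)/e(y_1)$, where $e=a_i^{\sigma\cup\pi}$ and both $i$ and $\sigma$ lie in $S_2$. By Lemma \ref{lem:reduce}(c) and \eqref{eq:shift},
$$
v^{\sigma\cup\pi\cup(i,y_1)}(y_t)\;\equiv\;W_t-\lambda W_1 .
$$
Thus every variable in \eqref{eq:list} agrees, up to a function of $Z$, with some $v^{\pi'}(y)$, where $\pi'$ and $y$ are as required in the claim. Since $H(v^{\pi'}(y)\mid v_Y)\geq H(v^{\pi'}(y)\mid Z)$, the claim will follow from \eqref{eq:chain} and Proposition \ref{pro:gain} once we know that, given $Z$, the vector $W$ takes at most $G^{2.9}$ values. Our hypothesis on staircases of size $\ell$ gives $G\geq\min(Q^{10},q)$.

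\medskip
\noindent{\it The number of values of $W$.}
In case (I), property (iii) shows that $W$ takes at most $|\Lambda|^5\leq\min(Q^{10},q^{20/7})\leq G^{2.9}$ values.

In case (II) we have $G=q$, and we show that $W$ avoids many planes. Choose $Q$ vectors $e=a_i^{\sigma\cup\pi}$, with $i$ and $\sigma$ in $S_2$, having distinct quotients $e(y_2)/e(y_1)$. They give $Q$ distinct points $p_e=(e(y_1):e(y_2):e(y_3))$ of a projective plane. Fix one such $e$, and let $\tau=\sigma\cup\pi\cup(i,y_3)$. Choose $Q$ slopes $\lambda$ of the staircase $A(S_1,\tau,y_1,y_2)$. Each has the form $f(y_2)/f(y_1)$, where $f=a_{i'}^{\sigma'\cup\tau}$, with $i'$ and $\sigma'$ in $S_1$. Because $a_i$ vanishes on $S_1$, we have $a_i^{\sigma'\cup\sigma\cup\pi}=e$. Two applications of Lemma \ref{lem:reduce}(c), together with \eqref{eq:shift}, now give
$$
v^{\sigma'\cup\tau\cup(i',y_1)}(y_2)\;\equiv\;\varphi_{e,\lambda}(W),
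$$
where
$$
\varphi_{e,\lambda}\;=\;\Bigl(X_2-\frac{e(y_2)}{e(y_3)}X_3\Bigr)-\lambda\Bigl(X_1-\frac{e(y_1)}{e(y_3)}X_3\Bigr).
$$
By (ii), the left-hand side of the congruence is never zero. Hence, given $Z$, the vector $W$ avoids a certain affine plane parallel to the kernel of $\varphi_{e,\lambda}$.

For fixed $e$, the $Q$ forms $\varphi_{e,\lambda}$ define distinct lines through $p_e$. For each line $L$, let $k_L$ be the number of pairs $(e,\lambda)$ that define it. Then $\sum k_L=Q^2$, and $\sum k_L(k_L-1)\leq Q(Q-1)$, since two points lie on only one line. By the Cauchy--Schwarz inequality, at least $Q^2/2$ distinct lines occur. Lemma \ref{lem:planes} now shows that, given $Z$, the number of values of $W$ is at most
$$
2q^4/Q^2\;\leq\;2q^{20/7}\;\leq\;q^{2.9},
$$
where the last inequality holds because $q>m$. This proves the claim, and hence the proposition.
\end{proof}

\section{Fields representing freedom matroids}

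For $Q\geq2$, let $N(Q)$ be the least $\ell$ such that every staircase of size $\ell$, over every finite field, has at least $Q$ slopes. By \eqref{eq:trivial}, we have $N(Q)\leq Q$, and there is no staircase of size $N(Q)$ over a field of order at most $Q$. The following lemma removes the hypothesis on subfields from Proposition \ref{pro:growth}.

\begin{lem}\label{lem:square}
If $Q\geq2$ is a power of $2$, then $N(Q^2)\leq N(Q)\,(32\log Q)^{21b}$.
\end{lem}

\begin{proof}
Put $L=(32\log Q)^b$ and $\ell_j=N(Q)L^{5j}$. We first show, for $0\leq j\leq4$, that there is no staircase of size $\ell_j$ over a field of order $q\leq Q^{2^j}$. The case $j=0$ was just noted.

Let $j\geq1$, and suppose that there is such a staircase over $F$, and hence one of every smaller size. Every proper subfield of $F$ has order at most $Q^{2^{j-1}}$. By Lemma \ref{lem:rigid} and induction, every staircase $B$ over $F$ of size at least $\ell_{j-1}$ therefore satisfies $K(B)=F$. Define $Q_0=Q$ and $Q_{i+1}=\min(Q_i^2,\lceil q^{4/7}\rceil)$. For $i=0,\dots,4$ in turn, apply Proposition \ref{pro:growth} with the parameters $Q_i$ and $\ell_{j-1}L^i$, noting that $Q_i\leq Q^{16}$. Each application shows that $Q_i<q^{4/7}$, and that all staircases of size $\ell_{j-1}L^{i+1}$ over $F$ have at least $Q_{i+1}$ slopes. The inequalities $Q_i<q^{4/7}$ force $Q_i=Q_{i-1}^2$ for $1\leq i\leq4$. Thus $Q_4=Q^{16}\geq q$, which is a contradiction.

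Now let $A$ be a staircase of size $\ell_4L$ over any finite field $F$. By what we have shown, and Lemma \ref{lem:rigid}, we have $q>Q^{16}$, and every staircase $B$ of size $\ell_4$ over $F$ satisfies $|K(B)|>Q^{16}$. Proposition \ref{pro:growth} gives $|\Lambda(A)|\geq\min(Q^2,q^{4/7})=Q^2$. Hence $N(Q^2)\leq\ell_4L=N(Q)L^{21}$.
\end{proof}

\begin{thm}\label{thm:main}
There is an absolute constant $c>0$ such that, if $n\geq3$ and there is an $n\times n$ totally nonsingular triangular matrix over a field of order $q$, then
$$
q\;\geq\;2^{2^{c\sqrt{\log n}}}.
$$
\end{thm}

\begin{proof}
Applying Lemma \ref{lem:square} to $Q=2^{2^i}$, for $0\leq i<j$, we obtain
$$
\log N\bigl(2^{2^j}\bigr)\;\leq\;1+21b\sum_{i=0}^{j-1}(i+5).
$$
Let $j=\lceil\log\log q\rceil$, so that $q\leq2^{2^j}$. Deleting the last two rows of the given matrix leaves a staircase of size $n-2$, and hence $n-2<N(2^{2^j})$. By Example \ref{exa:three} we have $q\geq3$, so $j$ is at most a constant multiple of $\log\log q$. It follows that $\log n\leq c^{-2}(\log\log q)^2$, for a suitable $c>0$.
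\end{proof}

In particular, for every fixed $s$, only finitely many $n$ admit such a matrix over a field of order at most $2^{(\log n)^s}$. This settles the question of Pudl\'ak described in the introduction.

\begin{cor}\label{cor:freedom}
If the factor $10$ occurs $k\geq3$ times in the word $w$, then every finite field over which $M_w$ is representable has order at least $2^{2^{c\sqrt{\log k}}}$. Hence, as $n\to\infty$, all but a vanishing proportion of the $2^n$ freedom matroids on $n$ elements require fields of order at least $2^{2^{c\sqrt{\log(n/5)}}}$.
\end{cor}

\begin{proof}
The first statement follows from Proposition \ref{pro:matrix} and Theorem \ref{thm:main}. In a uniformly random word of length $n$, the number of factors $10$ has mean $(n-1)/4$ and variance $O(n)$, and so is at least $n/5$ with probability tending to $1$.
\end{proof}

Recall that a {\it vector space secret sharing scheme} over $F$ assigns a vector to each participant, and a nonzero vector to the dealer, in such a way that a coalition is qualified if and only if its vectors span that of the dealer. Each participant then holds one element of $F$ as a share.

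\begin{cor}
Suppose that $2n$ participants, where $n\geq3$, are divided into $n$ levels of two, and that a coalition is qualified if and only if it contains at least $i$ members of the top $i$ levels, for every $i$. In any vector space scheme for this hierarchical threshold structure, each share has at least $2^{c\sqrt{\log n}}$ bits.
\end{cor}

\begin{proof}
Let $w=(10)^n0$. Identify the participants with the first $2n$ elements of $M_w$, the top level coming last, and the dealer with the final element $p$. The minimal qualified coalitions are the bases $B$ of $M_{(10)^n}$. Since $M_w$ is the free extension of this matroid by $p$, the sets $B\cup p$ are the circuits of $M_w$ that contain $p$. They are also the circuits containing $p$ in the matroid of the scheme. Every element lies in one of them, so both matroids are connected. By Lehman's theorem, a connected matroid is determined by the circuits through any one of its elements (see \cite[Section 4.3]{ox}). Hence the scheme represents $M_w$, and Corollary \ref{cor:freedom} applies.
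\end{proof}

Our argument loses a power of $\log Q$ each time that the number $Q$ of slopes is squared, and this accounts for the square root in Theorem \ref{thm:main}. We do not know whether fields of order exponential in $n$ are necessary.

\end{document}
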